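\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\eu}{\mathrm{e}}
\newcommand{\bx}{\mathbf{x}}
\DeclareMathOperator{\Corr}{Corr}
\DeclareMathOperator{\ov}{ov}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\title[Community Recovery in Subexponential Time]{Community Recovery Below the Kesten-Stigum Bound in Subexponential Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the cost of weak recovery in the hard phase \(d\lambda^2<1<d\lambda\) of the sparse stochastic block model with \(n\) vertices, \(q\) communities, average degree \(d\), and signal strength \(\lambda\). Let \(p\in(1,2)\) solve \(d\lambda^p=1\). For \(q\to\infty\) with \(q^p\le n\), we give an algorithm that labels a constant fraction of the vertices correctly in time \(n^{O(1)}\exp(O(nq^{-p}\log^2q))\), and we prove that polynomials of degree up to \(cnq^{-p}/\log^2q\) have vanishing correlation with the communities. The two bounds have the same exponent throughout the hard phase. For \(q=n^\chi\), this exponent is \(1-\chi\log d/\log(1/\lambda)\).
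\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The stochastic block model~\cite{HLL83} is a standard example of an inference problem that can be solvable in principle and yet appear intractable. Each of \(n\) vertices is placed in one of \(q\) hidden communities. A vertex has about \(d\lambda\) neighbors drawn from its own community and about \(d(1-\lambda)\) drawn from the whole graph. The task of weak recovery is to find, from the graph alone, a partition that agrees with the hidden one on a constant fraction of the vertices.

When \(q\to\infty\) and \(q\le n^{1-\Omega(1)}\), weak recovery is impossible if \(d\lambda<1\), and it takes polynomial time above the Kesten-Stigum (KS) bound \(d\lambda^2=1\)~\cite{CMSW25}. Between these curves lies the hard phase. In most of it, the known algorithms either do not apply or search over all partitions, while the known lower bounds rule out polynomials of degree at most \(n^c\) for a small unspecified \(c\). This leaves the following question open.
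\begin{center}
\begin{minipage}{0.82\textwidth}
\itshape
How hard is the hard phase? How does the cost of weak recovery depend on \(d\), \(\lambda\), and the number of communities?
\end{minipage}
\end{center}

We show that a single quantity, \(n/q^p\), governs both an algorithm and a lower bound in the low-degree model. An informal version of Theorem~\ref{thm:main} reads as follows.

\begin{thm}[Informal]
Suppose that \(d\lambda^2<1<d\lambda\), and let \(p\) solve \(d\lambda^p=1\). Ignoring powers of \(\log q\) in the exponent and in the degree, weak recovery is possible in time \(n^{O(1)}\exp(1+n/q^p)\), and it is impossible for polynomials of degree below \(n/q^p\).
\end{thm}

Near \(d\lambda=1\), the cost is essentially that of guessing an entire community. It falls continuously as the signal grows. Near the KS bound it is essentially that of guessing \(n/q^2\) vertices.

\subsection{Related Work}

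For fixed \(q\), Decelle, Krzakala, Moore, and Zdeborov\'a~\cite{DKMZ11} predicted that efficient recovery is possible exactly above the KS bound. The algorithmic half was proved in~\cite{Mas14,MNS18,BLM15,AS18}. Abbe and Sandon~\cite{AS18} and Banks, Moore, Neeman, and Netrapalli~\cite{BMNN16} showed that exhaustive search can succeed below the bound when \(q\) is large enough.

The closest work to ours is that of Chin, Mossel, Sohn, and Wein~\cite{CMSW25}, who let \(q\) grow with \(n\). They recover the communities by exhaustive search when \(d\lambda>14\). For \(q=n^\chi\) with \(\chi>1/2\), they give a polynomial-time algorithm when \(d\lambda^{1/\chi}>C(\log d)^2\), and they ask whether \(d\lambda^{1/\chi}\) determines the computational transition. Carpentier, Giraud, and Verzelen~\cite{CGV25a,CGV25b} support this with algorithms for denser graphs and a lower bound for polynomials of logarithmic degree. Their bounds match up to powers of \(\log n\) in the signal, and they ask for the exact threshold.

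Low-degree lower bounds for the block model began with the testing result of Hopkins and Steurer~\cite{HS17}. In the estimation framework of Schramm and Wein~\cite{SW22}, Sohn and Wein~\cite{SW25} proved that degree \(n^c\) fails below the KS bound for fixed \(q\). This was extended to \(q\le n^{1/2-\Omega(1)}\) in~\cite{CMSW25}. Ding, Hua, Slot, and Steurer~\cite{DHSS25} and Li~\cite{Li26} derive hardness of recovery from low-degree conjectures for testing, for slowly growing \(q\) and for \(q\ll n^{1/8}\), respectively. Fu, Jones, Sohn, and Wein~\cite{FJSW26} recently reached degree \(o(n)\) in the spiked Wigner model with a fixed prior. Our lower bound uses the duality of~\cite{SW25}, and, as in~\cite{FJSW26}, our dual certificate has label-dependent coefficients indexed by exploration histories. The recursion that produces it is of the Kirkwood-Salsburg type used for polymer models~\cite{GK71}.

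Subexponential tradeoffs obtained by enumerating small subsets are known for densest subgraph~\cite{BCCFV10} and sparse PCA~\cite{DKWB24}. For planted submatrix, a matching degree bound is proved in~\cite{SW25}. We are not aware of an earlier tradeoff of this kind for the sparse block model.

Our algorithm uses the two-witness principle: over a large alphabet, a label seen in two separate branches at a vertex is probably the label of that vertex. This principle appears for trees in~\cite{Mos01,MS04}, and Kanade, Mossel, and Schramm~\cite{KMS16} use it in block models where a fraction of the labels is revealed. Lee~\cite{Lee26} uses it on trees to amplify a vanishing fraction of correct labels, and iterates a two-witness decoder whose error is essentially squared at each application. Lemma~\ref{lem:false} is a version of that squaring estimate for graphs.

\subsection{Main Results}

\begin{defin}[Stochastic Block Model]
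Let \(q\ge2\), \(d>0\), and \(\lambda\in(0,1)\). The labels \(\sigma_1,\dots,\sigma_n\) are independent and uniform in \([q]\). Put
\[w_{uv}:=q\one\{\sigma_u=\sigma_v\}-1.\]
Given \(\sigma\), each pair \(e=\{u,v\}\) is an edge of \(G\) independently with probability \(\pi_e:=\frac dn(1+\lambda w_e)\). We write \(Y_e\) for the indicator of this event. The largest edge probability is \(\bar\pi:=\frac dn(1+\lambda(q-1))\), and we assume that \(\bar\pi<1\).
\end{defin}

\begin{defin}[Overlap/Low-Degree Correlation]
The \emph{overlap} of \(\hat\sigma\in[q]^n\) with the true labels is
\[\ov(\hat\sigma,\sigma):=\max_{\varpi}\frac1n\,|\{v:\varpi(\hat\sigma_v)=\sigma_v\}|,\]
where \(\varpi\) ranges over the permutations of \([q]\). The \emph{degree-\(D\) correlation} is
\[\Corr_{\le D}:=\sup_{f}\frac{\E[f(Y)w_{12}]}{\sqrt{\E[f(Y)^2]\,\E[w_{12}^2]}},\]
where \(f\) ranges over the real polynomials of degree at most \(D\) with \(\E f(Y)^2>0\).
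\end{defin}

These are the measures of success used in~\cite{CMSW25}. Our main theorem concerns the following regime.

\begin{assumption}\label{ass}
The numbers \(d\), \(\lambda\), and \(\chi_0\in(0,1)\) do not depend on \(n\), and
\begin{enumerate}
\item \(d\lambda^2<1<d\lambda\), and
\item \(2\le q\le n^{\chi_0}\).
\end{enumerate}
In this case, we set \(p:=\frac{\log d}{\log(1/\lambda)}\in(1,2)\) and \(s_*:=\max\{1,n/q^p\}\).
\end{assumption}

A path count explains the scale \(n/q^p\). Suppose that we know \(k\) vertices of one community. Pairs of them are joined by about \(k^2(d\lambda)^\ell q/n\) paths of length \(\ell\) inside the community, and by about \(k^2d^\ell/n\) other such paths. The first kind dominates while \(q\lambda^\ell\gg1\), and then the midpoints of the paths are mostly new members of the community. At the largest usable length we have \(d^\ell\approx q^p\), so we find about \(k^2q^p/n\) new members. This exceeds \(k\) when \(k\gg n/q^p\). We therefore call \(s_*\) the critical seed size.

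\begin{thm}\label{thm:main}
Suppose that Assumption~\ref{ass} holds and \(q\to\infty\). There are constants \(c,\delta>0\), depending only on \(d,\lambda,\chi_0\), such that the following hold.
\begin{enumerate}
\item A deterministic algorithm with running time \(n^{O(1)}\exp(O(s_*\log^2q))\) outputs \(\hat\sigma\) satisfying \(\ov(\hat\sigma,\sigma)\ge\delta\) with probability \(1-o(1)\).
\item If \(1\le D\le\dfrac{cn}{q^p\log^2q}\), then \(\Corr_{\le D}^2=O\!\left(\dfrac{q\log q}{n}\right)=o(1)\).
\end{enumerate}
\end{thm}

\begin{rem}
Part (2) is an unconditional statement about polynomials. Reading it as a bound on running time relies on the usual heuristic that degree \(D\) corresponds to time \(\exp(D)\), up to logarithmic factors in the exponent~\cite{Hop18}. It is in this sense that the two parts match. The algorithm in part (1) knows the model parameters, and we do not claim that it is itself a low-degree polynomial. We have not optimized \(\delta\).
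\end{rem}

Theorem~\ref{thm:main} follows from two more precise statements. The first does not need Assumption~\ref{ass}, and it holds at every edge density.

\begin{thm}\label{thm:lower}
There are universal constants \(c,C>0\) with the following property. If \(r\in[1,2]\) and \(\eps\in(0,1]\) satisfy \(d\lambda^r\le \eu^{-\eps}(1-\bar\pi)\), then
\[\Corr_{\le D}^2\le\frac{Cq}{(1-\lambda)\eps n}\qquad\text{for all }1\le D\le c(1-\lambda)^3\eps^2\frac{n}{q^r}.\]
\end{thm}

With \(r=2\) and fixed \(d,\lambda\) strictly below the KS bound, this raises the degree in~\cite{SW25,CMSW25} from a small power of \(n\) to order \(n/q^2\) in the assortative symmetric model. For bounded \(q\), the degree is linear in \(n\).

\begin{thm}\label{thm:upper}
Under Assumption~\ref{ass}, there are positive constants \(C,\eta,\delta,q_0\), depending only on \(d,\lambda,\chi_0\), with the following property. If \(q\ge q_0\) and \(s\) is an integer with \(1\le s\le\eta n/q\), then a deterministic algorithm with running time \(n^{O(1)}(4\eu q)^{2s}\) outputs \(\hat\sigma\) such that
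\[\Pr(\ov(\hat\sigma,\sigma)\ge\delta)\ge1-C\sqrt{s_*/s}-o(1)\qquad\text{as }n\to\infty.\]
\end{thm}

When \(s_*=1\), we may take \(s\) to be a large constant. Together with Theorem~\ref{thm:main}, this gives the following picture for polynomially many communities.

\begin{cor}\label{cor}
Let \(d\lambda^2<1<d\lambda\) and \(q=\lceil n^\chi\rceil\), where \(\chi\in(0,1)\).
\begin{enumerate}
\item If \(d\lambda^{1/\chi}<1\), then weak recovery is possible in time \(\exp(n^{1-p\chi+o(1)})\), and \(\Corr_{\le D}\to0\) for some \(D=n^{1-p\chi-o(1)}\).
\item If \(d\lambda^{1/\chi}\ge1\), then weak recovery is possible in polynomial time, with any fixed success probability less than one.
\end{enumerate}
\end{cor}

\begin{rem}
The two ends of the tradeoff sharpen results of~\cite{CMSW25}. For \(\chi>1/2\), the exponent reaches zero exactly at \(d\lambda^{1/\chi}=1\). At constant average degree, this locates the transition asked about in~\cite{CMSW25,CGV25a}. At the other end, the condition \(d\lambda>14\) for information-theoretic recovery improves to the optimal \(d\lambda>1\) when \(q\to\infty\) and \(q\le n^{\chi_0}\). (If \(d\lambda^2\ge1\), first lower \(d\) by deleting edges at random.)
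\end{rem}

\begin{example}
Take \(d=8\) and \(\lambda=1/4\), so that \(p=3/2\). With \(q=n^{1/2}\) communities, a search over partitions takes time \(\exp(n^{1+o(1)})\), and a search over single communities takes time \(\exp(n^{1/2+o(1)})\). Our algorithm takes time \(\exp(n^{1/4+o(1)})\), and polynomials of degree \(cn^{1/4}/\log^2 n\) fail.
\end{example}

\subsection{Proof Idea}

Section~\ref{sec:lower} proves the lower bound. By duality, it is enough to write the two-point function of the Potts model on an arbitrary graph \(H\) as a sum, over subgraphs \(\beta\subset H\), of expectations of small functions \(u_\beta(\sigma)\). We expand the Potts weight and extract one connected piece at a time. Each extraction temporarily removes the edges adjacent to the piece. We restore these edges in a fixed order, and each correction term yields a further piece.

Two features of this construction give the right exponent. First, every piece is divided by its own conditional partition function. A piece of weight \(t\) then contributes roughly \(\min\{t,t^2\}\le t^r\) to the squared norm, rather than \(t^2\). Second, the fixed order ensures that a subgraph with \(\nu\) independent cycles is produced only \(C^{\nu+1}\) times. The sum over subgraphs is then bounded by a geometric series with ratio of order \(Dq^r/(\eps^2n)\).

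Section~\ref{sec:growth} shows how to grow a community from a seed set. We split the seeds into two halves, run a breadth-first search from each half, and keep the vertices adjacent to both frontiers. The searches multiply the number of members but dilute them. Requiring two witnesses removes the dilution. Each round enlarges the seed set by a constant factor and uses only unexamined pairs of vertices.

Section~\ref{sec:unseeded} removes the seeds by trying many seed sets, so we must control what a wrong guess can produce. Any run that finishes exhibits many vertices with two neighbors in one small connected set. A union bound shows that every such collection contains a constant fraction of some community. A greedy selection then produces the partition.

\section{Low-Degree Hardness Below the Critical Seed Size}\label{sec:lower}

In this section, we prove Theorem~\ref{thm:lower}, and \(C\) denotes a universal constant that may change between lines. We identify a graph with its edge set \(F\subset\binom{[n]}2\), write \(V(F)\) for the set of endpoints of its edges, and identify \([q]\) with \(\mathbb Z_q\). Put \(g_e:=1+\lambda w_e\) and \(\kappa:=1/(1-\lambda)\). We write \(g^F:=\prod_{e\in F}g_e\), and we define \(w^F\), \(\pi^F\), and \(Y^F\) in the same way. For a function \(\Phi\) of the labels, let
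\[Z_F[\Phi]:=\E[\Phi\,g^F].\]
For \(I\subset[n]\), let \(\partial I\) be the set of pairs with at least one endpoint in \(I\). Let \(\E_I\) denote the average over the labels in \(I\), with all other labels held fixed.

\subsection{Duality and the Bridge Expansion}

We use the following form of the duality of~\cite{SW25}.

\begin{lem}\label{lem:dual}
Suppose that the functions \(u_\beta=u_\beta(\sigma)\) satisfy
\begin{equation}\label{eq:dual}
Z_H[w_{12}]=\sum_{\beta\subset H}Z_H[u_\beta]
\end{equation}
for every graph \(H\) with at most \(D\) edges. Then
\[(q-1)\Corr_{\le D}^2\le\sum_{|\beta|\le D}\left(\frac{d}{n(1-\bar\pi)}\right)^{|\beta|}Z_\beta[u_\beta^2].\]
\end{lem}

\begin{proof}
Let \(\psi_\beta:=\prod_{e\in\beta}\frac{Y_e-\pi_e}{1-\pi_e}\) and \(U:=\sum_{|\beta|\le D}u_\beta\psi_\beta\). The edges are independent given \(\sigma\), so
\[\E[Y^H\psi_\beta\mid\sigma]=\one\{\beta\subset H\}\,\pi^H\quad\text{and}\quad\E[\psi_\beta\psi_{\beta'}\mid\sigma]=\one\{\beta=\beta'\}\prod_{e\in\beta}\frac{\pi_e}{1-\pi_e}.\]
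Since \(\pi^H=(d/n)^{|H|}g^H\), the first identity and~\eqref{eq:dual} give \(\E[Y^HU]=\E[Y^Hw_{12}]\) whenever \(|H|\le D\). Hence \(\E[fw_{12}]^2=\E[fU]^2\le\E[f^2]\,\E[U^2]\) for every \(f\) of degree at most \(D\). The second identity bounds \(\E[U^2]\) by the stated sum, and \(\E[w_{12}^2]=q-1\).
\end{proof}

\begin{defin}[Admissible Graph/Bridge]
A graph is \emph{admissible} if it is connected, contains the vertices \(1\) and \(2\), and has degree at least two at each of its other vertices.

Let \(S\subset[n]\). A nonempty graph \(\gamma\) is an \emph{\(S\)-bridge} if any two of its edges are linked by a sequence of edges of \(\gamma\) in which consecutive edges share an endpoint outside \(S\). In particular, an \(S\)-bridge containing an edge inside \(S\) consists of that edge alone. The bridge is \emph{leafless} if every vertex of \(V(\gamma)\setminus S\) has degree at least two in \(\gamma\).
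\end{defin}

Fix a total order on \(\binom{[n]}2\). For a set \(Q\) of pairs, write \(Q^{\ge e}:=\{f\in Q:f\ge e\}\).

\begin{defin}[History]
A \emph{history} is a sequence of graphs \((\gamma_0,\dots,\gamma_t)\), with \(t\ge0\), of the following form. Write \(\beta_i:=\gamma_0\cup\dots\cup\gamma_i\).
\begin{enumerate}
\item The graph \(\gamma_0\) is admissible. We set \(I_0:=V(\gamma_0)\) and \(Q_0:=\partial I_0\setminus\gamma_0\).
\item For \(i\ge1\), the graph \(\gamma_i\) is a leafless \(V(\beta_{i-1})\)-bridge with \(\gamma_i\cap Q_{i-1}\ne\emptyset\). We set
\[I_i:=V(\gamma_i)\setminus V(\beta_{i-1}),\qquad e_i:=\max(\gamma_i\cap Q_{i-1}),\qquad Q_i:=\big(Q_{i-1}^{\ge e_i}\cup\partial I_i\big)\setminus\gamma_i.\]
\end{enumerate}
The \emph{union} of the history is \(\beta_t\). Its \emph{weight} is \(\Phi_t:=(-1)^t\prod_{i=0}^ta_i/z_i\), where
\[a_0:=\lambda^{|\gamma_0|}\E[w_{12}w^{\gamma_0}],\qquad a_i:=\lambda^{|\gamma_i|}\E_{I_i}[w^{\gamma_i}]\ \ (i\ge1),\qquad z_i:=\E_{I_i}[g^{\gamma_i}]>0.\]
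\end{defin}

The set \(Q_i\) records the pairs that are temporarily removed. By induction, \(Q_i\subset\partial V(\beta_i)\setminus\beta_i\), the graphs \(\gamma_i\) are edge-disjoint, and every \(\beta_i\) is admissible. The sets \(I_i\) partition \(V(\beta_t)\), and \(\Phi_t\) depends only on the labels in \(V(\beta_t)\). Define \(u_\beta\) to be the sum of the weights of all histories with union \(\beta\). In particular, \(u_\beta=0\) unless \(\beta\) is admissible.

\begin{lem}\label{lem:expansion}
The functions \(u_\beta\) satisfy~\eqref{eq:dual} for every graph \(H\).
\end{lem}

\begin{proof}
Expanding the product \(g^H\) gives \(Z_H[w_{12}]=\sum_{A\subset H}\lambda^{|A|}\E[w_{12}w^A]\). Suppose that \(A\) does not connect \(1\) to \(2\). Add one uniform element of \(\mathbb Z_q\) to all labels in the component of \(2\). This preserves \(w^A\) and the law of \(\sigma\), and it averages \(w_{12}\) to zero. Such terms therefore vanish.

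We group the remaining terms by the component \(\gamma_0\) of \(A\) that contains \(1\) and \(2\). Since \(\E_{\{v\}}w_{uv}=0\), only admissible \(\gamma_0\) contribute. The rest of \(A\) is an arbitrary subset of \(H\setminus\partial I_0\). As \(H\setminus Q_0=(H\setminus\partial I_0)\cup\gamma_0\), we obtain
\begin{equation}\label{eq:start}
Z_H[w_{12}]=\sum_{\gamma_0\subset H}a_0\,Z_{H\setminus\partial I_0}[1]=\sum_{\gamma_0\subset H}Z_{H\setminus Q_0}[\Phi_0].
\end{equation}

Now fix a history with \(\beta_t\subset H\). We claim that
\begin{equation}\label{eq:step}
Z_{H\setminus Q_t}[\Phi_t]=Z_H[\Phi_t]+\sum_{\gamma_{t+1}\subset H}Z_{H\setminus Q_{t+1}}[\Phi_{t+1}],
\end{equation}
where the sum is over the extensions of the history by one graph. Put \(S:=V(\beta_t)\) and \(F_e:=H\setminus Q_t^{\ge e}\). Restoring the edges of \(Q_t\cap H\) in increasing order gives the telescoping sum
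\[Z_H[\Phi_t]-Z_{H\setminus Q_t}[\Phi_t]=\sum_{e\in Q_t\cap H}Z_{F_e}[\lambda w_e\Phi_t].\]
In the term indexed by \(e\), expand \(g^{F_e}=\sum_{A\subset F_e}\lambda^{|A|}w^A\). Let \(\gamma\) be the maximal \(S\)-bridge in \(A\cup\{e\}\) that contains \(e\), and let \(I:=V(\gamma)\setminus S\). Given \(\gamma\), the set \(A\setminus\gamma\) is an arbitrary subset of \(F_e\setminus\partial I\). Thus
\[Z_{F_e}[\lambda w_e\Phi_t]=\sum_{\gamma}\E\big[\Phi_t\,\lambda^{|\gamma|}w^\gamma\,g^{F_e\setminus\partial I}\big],\]
where \(\gamma\) ranges over the \(S\)-bridges with \(e\in\gamma\) and \(\gamma\setminus\{e\}\subset F_e\). These two conditions say exactly that \(\gamma\subset H\) and \(e=\max(\gamma\cap Q_t)\).

Inside the last expectation, only \(w^\gamma\) depends on the labels in \(I\). Its average over these labels is zero unless \(\gamma\) is leafless. Hence the contributing pairs \((e,\gamma)\) are the extensions \((e_{t+1},\gamma_{t+1})\) with \(\gamma_{t+1}\subset H\). For such an extension, we may replace \(\lambda^{|\gamma|}w^\gamma\) by \(g^\gamma a_{t+1}/z_{t+1}\), because the two have the same average over the labels in \(I\). Since \((F_e\setminus\partial I)\cup\gamma=H\setminus Q_{t+1}\), the expectation equals \(-Z_{H\setminus Q_{t+1}}[\Phi_{t+1}]\). This proves~\eqref{eq:step}.

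Substitute~\eqref{eq:step} repeatedly into~\eqref{eq:start}. Each extension uses a new edge of \(H\), so the process stops. What remains is the sum of \(Z_H[\Phi_t]\) over all histories whose union is contained in \(H\), which is~\eqref{eq:dual}.
\end{proof}

\subsection{The Norm of the Certificate}

Let \(\beta\) be admissible. Its \emph{branch vertices} are \(1\), \(2\), and the vertices of degree at least three. They cut \(\beta\) into \emph{segments}, which are paths, possibly closed, whose ends are branch vertices and whose interior vertices are not. Let \(m=m(\beta)\) be the number of segments, and let \(\nu=\nu(\beta):=|\beta|-|V(\beta)|+1\). The degrees of the branch vertices sum to \(2m\).

Consider a history with union \(\beta\). If \(v\in I_i\) is not a branch vertex, then it has degree two in \(\beta\) and degree at least two in \(\gamma_i\). Therefore
\begin{equation}\label{eq:nonbranch}
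\text{both edges of \(\beta\) at a non-branch vertex of \(I_i\) belong to \(\gamma_i\).}
\end{equation}
It follows that each \(\gamma_i\) is a union of segments whose interior vertices lie in \(I_i\).

\begin{lem}\label{lem:histories}
At most \(16^{m}\) histories have union \(\beta\).
\end{lem}

\begin{proof}
We show that, given \(\beta\), a history can be identified by at most \(4m\) adaptive yes-or-no questions. Suppose that \(\gamma_0,\dots,\gamma_{i-1}\) are known, where \(i\ge1\). If their union is \(\beta\), then the history has ended. Otherwise, go through \(Q_{i-1}\cap\beta\) in increasing order, asking whether each edge is \(e_i\), until the answer is yes. Call these questions of the first kind.

Next, explore \(\gamma_i\) starting from \(e_i\). When we first reach a vertex \(v\notin V(\beta_{i-1})\), we determine the edges of \(\gamma_i\) at \(v\). If \(v\) is not a branch vertex, they are given by~\eqref{eq:nonbranch}. Otherwise, we ask one question for each edge of \(\beta\) at \(v\). This finds all of \(\gamma_i\), because \(\gamma_i\) is a bridge. We find \(\gamma_0\) in the same way, starting from the vertex \(1\). The sets \(I_i\) are disjoint, so all the explorations together use at most \(2m\) questions.

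It remains to count the questions of the first kind. An edge \(f\) that is asked about at stage \(i\) satisfies \(f\in Q_{i-1}\) and \(f\le e_i\), so \(f\notin Q_i\). The edge \(f\) can enter the sets \(Q_j\) only at a stage \(j\) with \(f\in\partial I_j\setminus\gamma_j\). By~\eqref{eq:nonbranch}, \(f\) then has a branch vertex in \(I_j\) as an endpoint. Hence \(f\) is asked about at most once for each of its endpoints that is a branch vertex. This gives at most \(2m\) further questions.
\end{proof}

\begin{lem}\label{lem:weight}
Let \(r\in[1,2]\). Every history with union \(\beta\) satisfies
\[Z_\beta[\Phi_t^2]\le q^2\kappa^{m}\big(\lambda^{|\beta|}q^{\nu}\big)^r.\]
\end{lem}

\begin{proof}
Averaging over the labels in \(I_i\) gives \(Z_{\beta_i}[\Phi_i^2]=Z_{\beta_{i-1}}[\Phi_{i-1}^2a_i^2/z_i]\) for \(i\ge1\). Also, \(Z_{\beta_0}[\Phi_0^2]=a_0^2/z_0\). Put \(\tilde a_0:=a_0/q\), and \(\tilde a_i:=a_i\) for \(i\ge1\). Then
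\begin{equation}\label{eq:product}
Z_\beta[\Phi_t^2]\le q^2\prod_{i=0}^t\max_\sigma\frac{\tilde a_i^2}{z_i}.
\end{equation}

We first bound \(z_i\) from below. For \(v\notin\{u,x\}\), we have \(\E_{\{v\}}w_{uv}=0\) and \(\E_{\{v\}}[w_{uv}w_{vx}]=w_{ux}\), including when \(u=x\). Let \(P\) be a segment of length \(\ell\) with ends \(u\) and \(x\). Averaging over its interior turns \(\lambda^\ell w^P\) into \(\lambda^\ell w_{ux}\), and it turns \(g^P\) into \(1+\lambda^\ell w_{ux}\). Since \(w_{ux}\in\{-1,q-1\}\),
\[\kappa(1+\lambda^\ell w_{ux})\ge\max\{1,|\lambda^\ell w_{ux}|\}.\]
Multiply this over the \(m_i\) segments of \(\gamma_i\), and average over the branch vertices in \(I_i\). Using \(|w_{12}|\le q\) when \(i=0\), we obtain \(\kappa^{m_i}z_i\ge\max\{1,|\tilde a_i|\}\ge|\tilde a_i|^{2-r}\). Therefore
\begin{equation}\label{eq:interpolate}
\tilde a_i^2/z_i\le\kappa^{m_i}|\tilde a_i|^r.
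\end{equation}

We bound \(\tilde a_i\) by the classical flow expansion. Orient the edges, and write
\[w_{uv}=\sum_{j\in\mathbb Z_q\setminus\{0\}}\omega^{j(\sigma_u-\sigma_v)},\]
where \(\omega\) is a primitive \(q\)th root of unity. Then \(\E_{I_i}[w^{\gamma_i}]\) is a sum of terms of modulus one. They are indexed by the assignments of nonzero elements of \(\mathbb Z_q\) to the edges that have zero net flow at every vertex of \(I_i\). A connected multigraph with \(E\) edges and \(V\) vertices has exactly \(q^{E-V+1}\) flows with values in \(\mathbb Z_q\), since the values outside a spanning tree are free and determine the rest.

For \(i\ge1\), apply this count to \(\gamma_i\) with its vertices in \(V(\beta_{i-1})\) merged into one. There is at least one such vertex, because \(e_i\in\partial V(\beta_{i-1})\), and conservation on \(I_i\) implies conservation at the merged vertex. For \(i=0\), apply it to \(\gamma_0\) with an additional edge from \(1\) to \(2\). We find
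\[|\tilde a_0|\le\lambda^{|\gamma_0|}q^{|\gamma_0|-|I_0|+1}\quad\text{and}\quad|\tilde a_i|\le\lambda^{|\gamma_i|}q^{|\gamma_i|-|I_i|}\ \ (i\ge1).\]
The product of these bounds is \(\lambda^{|\beta|}q^\nu\). Since \(\sum_im_i=m\), the claim follows from~\eqref{eq:product} and~\eqref{eq:interpolate}.
\end{proof}

\begin{lem}\label{lem:count}
Every admissible graph satisfies \(m\le3\nu+1\). The number of admissible graphs with \(\ell\) edges and given values of \(m\) and \(\nu\) is at most
\[C^{\nu+1}\nu^\nu\binom{\ell-1}{m-1}n^{\ell-\nu-1},\]
with the convention \(0^0=1\).
\end{lem}

\begin{proof}
Replacing each segment by one edge gives a connected multigraph with \(m\) edges on \(b=m-\nu+1\) vertices. Counting degrees gives \(2m\ge3(b-2)+2\). Hence \(b\le2\nu+2\) and \(m\le3\nu+1\).

Up to the names of the vertices other than \(1\) and \(2\), this multigraph is determined by a plane spanning tree rooted at \(1\), the position of \(2\), and a multiset of \(\nu\) further edges. There are at most \(4^bb\binom{b^2+\nu}{\nu}\le C^{\nu+1}\nu^\nu\) choices, since \(b^2+\nu\le17\nu^2\) for \(\nu\ge1\). There are \(\binom{\ell-1}{m-1}\) choices for the lengths of the segments. Finally, each of the \(\ell-\nu-1\) vertices other than \(1\) and \(2\) has at most \(n\) possible names.
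\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
By Lemmas~\ref{lem:histories} and~\ref{lem:weight} and the triangle inequality for the norm \(Z_\beta[(\cdot)^2]^{1/2}\),
\[Z_\beta[u_\beta^2]\le q^2(256\kappa)^m\lambda^{r|\beta|}q^{r\nu}.\]
Combine this with Lemmas~\ref{lem:dual},~\ref{lem:expansion}, and~\ref{lem:count}. Since \(d\lambda^r/(1-\bar\pi)\le\eu^{-\eps}\), we get
\[(q-1)\Corr_{\le D}^2\le\frac{q^2}{n}\sum_{0\le\nu\le D}C^{\nu+1}\kappa^{3\nu+1}\left(\frac{\nu q^r}{n}\right)^{\nu}\ \sum_{m=1}^{3\nu+1}\ \sum_{\ell\le D}\binom{\ell-1}{m-1}\eu^{-\eps\ell}.\]
Put \(x:=\eps+\nu/D\le2\). For \(\ell\le D\), we have \(\eu^{-\eps\ell}\le\eu^{\nu}\eu^{-x\ell}\). The innermost sum is therefore at most
\[\eu^\nu(\eu^x-1)^{-m}\le\eu^\nu(2/x)^{3\nu+1}\le C^{\nu+1}\eps^{-2\nu-1}D^\nu/\nu^\nu.\]
Hence
\[\Corr_{\le D}^2\le\frac{C\kappa q}{\eps n}\sum_{\nu\ge0}\left(\frac{C\kappa^3Dq^r}{\eps^2n}\right)^\nu.\]
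For a small enough universal \(c\), the ratio of this series is at most \(1/2\).
\end{proof}

\section{Growing a Community from a Seed Set}\label{sec:growth}

From now on, Assumption~\ref{ass} holds, \(n\) is large, and constants may depend on \(d,\lambda,\chi_0\). Put
\[N:=n/q,\qquad\mu:=d\lambda>1,\qquad\tau:=N^{-1/3},\qquad V_i:=\{v:\sigma_v=i\}.\]
We call \(\sigma\) \emph{balanced} if \(\big||V_i|-N\big|\le\tau N\) for every \(i\in[q]\). Since \(N\ge n^{1-\chi_0}\), the Chernoff bound shows that \(\sigma\) is balanced with probability \(1-o(1)\). In this section and the next, probabilities are conditional on a fixed balanced \(\sigma\), unless stated otherwise.

A vertex of \(V_i\) and another vertex of \(V_{i'}\) are adjacent with probability \(A_{ii'}/N\le d/N\), where
\begin{equation}\label{eq:A}
A:=\mu I+\frac{d-\mu}{q}\one\one^\top,\qquad\text{so that}\qquad A^t=\mu^tI+\frac{d^t-\mu^t}{q}\one\one^\top.
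\end{equation}

Let \(R:=\lceil4/(1-\chi_0)\rceil\) and \(L:=2^{11}R\). The constant \(\eta\le1/(2R)\) will be fixed in Lemma~\ref{lem:true}. Let \(s\) be an integer with \(4s_*\le s\le\eta N\). Define
\[k_j:=R^js,\qquad\eps_j:=\sqrt{s_*/k_j}\le1/2,\qquad J:=\max\{j:k_j\le\eta N\}.\]
For \(0\le j\le J\), let \(h_j\ge0\) be the integer satisfying
\begin{equation}\label{eq:h}
k_j\mu^{2h_j}<LN\le k_j\mu^{2h_j+2}.
\end{equation}
We have \(h_j=O(\log n)\), so \((h_j+1)\tau=o(1)\) and \((1+\tau)^{h_j}\le2\). Moreover, \(\mu=\lambda^{-(p-1)}\) and \(1/(p-1)>1\), so~\eqref{eq:h} gives
\begin{equation}\label{eq:key}
\frac{\lambda^{-2h_j}}{q}=\left(\frac{\mu^{2h_j}}{q^{p-1}}\right)^{1/(p-1)}\le\left(\frac{Ln}{q^pk_j}\right)^{1/(p-1)}\le C\eps_j^2.
\end{equation}
This inequality is where the critical seed size enters the analysis.

\begin{defin}[Growth Procedure]
The input is a set \(S_0\) of \(2s\) vertices, which are marked as used. In round \(j=0,\dots,J\), do the following with \(h=h_j\).
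\begin{enumerate}
\item Let \(F_0\) consist of the first \(k_j\) vertices of \(S_j\), and let \(F_0':=S_j\setminus F_0\).
\item For \(t=0,\dots,h-1\), let \(F_{t+1}\) be the set of unused vertices with a neighbor in \(F_t\), and mark these vertices as used.
\item Afterwards, construct \(F_1',\dots,F_h'\) from \(F_0'\) in the same way.
\item Let \(T_j\) be the set of unused vertices with a neighbor in \(F_h\) and a neighbor in \(F_h'\). If \(|T_j|<2k_{j+1}\), abort. Otherwise, let \(S_{j+1}\) consist of the first \(2k_{j+1}\) vertices of \(T_j\), and mark these vertices as used.
\end{enumerate}
The procedure \emph{finishes} if it produces \(S_{J+1}\).
\end{defin}

\begin{prop}\label{prop:growth}
Let \(S_0\) be a fixed subset of \(V_i\) of size \(2s\). With probability at least \(1-C\sqrt{s_*/s}\), the growth procedure finishes and \(|S_{J+1}\setminus V_i|\le\sqrt{s_*N}\).
\end{prop}

We may take \(i=1\). We reveal the graph only as the procedure needs it. To \emph{scan} a set is to reveal the pairs between that set and the currently unused vertices. Steps (2) and (3) scan one layer at a time, and step (4) scans \(F_h\cup F_h'\). Each vertex is scanned at most once, and only after it has been marked as used. Hence no pair is revealed twice. Given the past, the pairs revealed in a scan are independent and have their original probabilities.

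Set \(B_0:=2(d+2)\) and \(B:=2B_0\sqrt L\,\mu/(\mu-1)+2R\). Let \(\mathcal G_j\) be the event that \(S_j\) is produced and that, at that moment,
\[|S_j\setminus V_1|\le\eps_jk_j\qquad\text{and}\qquad\text{at most \(B\sqrt{k_jN}\) vertices of \(V_1\) are used.}\]
The event \(\mathcal G_0\) always holds.

In the next two lemmas, we fix \(j\le J\) and condition on an outcome of the earlier rounds for which \(\mathcal G_j\) holds. We drop the index \(j\) from \(k_j\), \(h_j\), and \(\eps_j\). Let \(\bx_t:=(|F_t\cap V_i|)_{i\in[q]}\), and define \(\bx_t'\) from \(F_t'\) in the same way. An unused vertex of \(V_i\) has a neighbor in \(F_t\) with probability at most \((A\bx_t)_i/N\). Therefore, coordinatewise,
\begin{equation}\label{eq:mean}
\E[\bx_{t+1}\mid\text{past}]\le(1+\tau)A\bx_t\quad(t<h),\qquad\text{and so}\qquad\E\bx_t\le2A^t\bx_0\quad(t\le h).
\end{equation}
The same bounds hold for \(\bx_t'\), even after conditioning on the outcome of step (2).

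\begin{lem}\label{lem:false}
We have \(\E|T_j\setminus V_1|\le C\eps^2k\).
\end{lem}

\begin{proof}
The sets \(F_h\) and \(F_h'\) are disjoint. Given steps (2) and (3), an unused vertex of \(V_i\) therefore lies in \(T_j\) with probability at most \((A\bx_h)_i(A\bx_h')_i/N^2\). Apply~\eqref{eq:mean} first to step (3) and then to step (2). Since \(|V_i|\le2N\),
\[\E|T_j\setminus V_1|\le\frac8N\sum_{i\ne1}(A^{h+1}\bx_0)_i\,(A^{h+1}\bx_0')_i.\]
The coordinates of \(\bx_0\) sum to \(k\), and those with \(i\ne1\) sum to at most \(\eps k\). By~\eqref{eq:A} and~\eqref{eq:key}, the Euclidean norm of \(((A^{h+1}\bx_0)_i)_{i\ne1}\) is at most
\[\mu^{h+1}\eps k+\frac{d^{h+1}k}{\sqrt q}=\mu^{h+1}k\left(\eps+\frac{\lambda^{-h-1}}{\sqrt q}\right)\le C\eps k\mu^h.\]
The same holds for \(\bx_0'\). By Cauchy-Schwarz and~\eqref{eq:h}, the expectation is at most \(C\eps^2k^2\mu^{2h}/N\le C\eps^2k\).
\end{proof}

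\begin{lem}\label{lem:true}
If the constant \(\eta\) is small enough, then the following hold with probability at least \(1-C\eps\): we have \(|T_j\cap V_1|\ge2Rk\), and round \(j\) marks at most \(B\sqrt{kN}\) vertices of \(V_1\) as used.
\end{lem}

\begin{proof}
Let \(x_t:=|F_t\cap V_1|\), \(y_t:=|F_t|\), and \(\xi_t:=x_t-\E[x_t\mid\text{past}]\). By~\eqref{eq:A},~\eqref{eq:key}, and~\eqref{eq:mean},
\[\E y_t\le2kd^t\qquad\text{and}\qquad\E x_t\le2k\mu^t(1+\lambda^{-t}/q)\le Ck\mu^t.\]
Given the past, \(x_t\) is a sum of independent indicators, so \(\E\xi_t^2\le\E x_t\le Ck\mu^t\). Consider the two inequalities
\begin{equation}\label{eq:good}
\sum_{t=1}^h\mu^{-t}|\xi_t|\le\frac k8\qquad\text{and}\qquad\sum_{t=0}^{h-1}\frac{\mu^{-t}y_t}{q}\le k.
\end{equation}
The first sum has mean at most \(C\sqrt k\le C\eps k\), since \(\mu>1\) and \(s_*\ge1\). The second has mean at most \(Ck\lambda^{-h}/q\le C\eps k\). Let \(\mathcal E\) be the event that~\eqref{eq:good} holds in step (2) and that its analogue holds in step (3). Markov's inequality gives \(\Pr(\mathcal E)\ge1-C\eps\). We now work on \(\mathcal E\). Every bound on \(x_t\) below also applies to \(x_t':=|F_t'\cap V_1|\).

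We begin with an upper bound. By~\eqref{eq:mean}, \(x_{t+1}\le(1+\tau)(\mu x_t+dy_t/q)+|\xi_{t+1}|\). Dividing by \(\mu^{t+1}\) and iterating gives
\[\mu^{-t}x_t\le2(k+dk+k/8)\le B_0k\qquad(t\le h).\]
By~\eqref{eq:h}, \(k\mu^h\le\sqrt{LkN}\). The number of vertices of \(V_1\) marked in this round is therefore at most
\[2B_0k\mu^h\frac{\mu}{\mu-1}+2Rk\le B\sqrt{kN}.\]

We turn to the lower bound. Put \(\rho:=k/N\le\eta\). Throughout the round, at least \((1-\tau-2B\sqrt\rho)N\) vertices of \(V_1\) are unused. When \(F_t\) is scanned, each of them has a neighbor in \(F_t\) with conditional probability at least
\[1-(1-\mu/N)^{x_t}\ge\frac{\mu x_t}{N}\left(1-\frac{\mu x_t}{N}\right)\ge\frac{\mu x_t}{N}\left(1-\mu B_0\sqrt{L\rho}\right).\]
Let \(\phi:=\tau+(2B+\mu B_0\sqrt L)\sqrt\rho\). We have \(h\le\log(L/\rho)/(2\log\mu)\), and the constants \(B_0\), \(B\), and \(L\) do not depend on \(\eta\). We can therefore fix \(\eta\) so small that \((h+1)\phi\le1/2\) for all \(\rho\le\eta\) and all large \(n\). The preceding bounds give \(x_{t+1}\ge(1-\phi)\mu x_t-|\xi_{t+1}|\). Since \(x_0\ge(1-\eps)k\ge k/2\),
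\[\mu^{-h}x_h\ge(1-h\phi)x_0-k/8\ge k/8.\]

The event \(\mathcal E\) is determined before step (4). In that step, at least \(N/2\) vertices of \(V_1\) are unused. They join \(T_j\) independently, each with probability at least
\[\frac{\mu x_h}{2N}\cdot\frac{\mu x_h'}{2N}\ge\frac{k^2\mu^{2h+2}}{256N^2}\ge\frac{Lk}{256N}.\]
Thus \(|T_j\cap V_1|\) has conditional mean at least \(Lk/512=4Rk\), and its conditional variance is at most its mean. By Chebyshev's inequality, it is below \(2Rk\) with probability at most \(1/k\le\eps\).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:growth}]
Condition on \(\mathcal G_j\). We have \(\eps_{j+1}k_{j+1}\ge\eps_jk_j\). By Lemma~\ref{lem:false} and Markov's inequality, \(|T_j\setminus V_1|\le\eps_{j+1}k_{j+1}\) with probability at least \(1-C\eps_j\). On the event in Lemma~\ref{lem:true}, the set \(S_{j+1}\subset T_j\) is produced, and the number of used vertices of \(V_1\) is at most \(2B\sqrt{k_jN}\le B\sqrt{k_{j+1}N}\), since \(R\ge4\). Hence \(\Pr(\mathcal G_{j+1}\mid\mathcal G_j)\ge1-C\eps_j\).

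Since \(\sum_j\eps_j\le2\eps_0\), the event \(\mathcal G_{J+1}\) has probability at least \(1-C\sqrt{s_*/s}\). Finally, \(\eps_{J+1}k_{J+1}=\sqrt{s_*k_{J+1}}\le\sqrt{s_*N}\).
\end{proof}

\section{Recovery Without Seeds}\label{sec:unseeded}

We now prove Theorems~\ref{thm:upper} and~\ref{thm:main}. The algorithm runs the growth procedure from too many seed sets for the estimates of Section~\ref{sec:growth} to control them all. Instead, we extract from each finished run a structure that the graph is unlikely to contain by accident.

Since \(k_J>\eta N/R\), inequality~\eqref{eq:h} shows that \(h_J\) is at most a constant integer \(h_*\). Put \(M:=2(2h_*+3)\).

\begin{defin}[Witnessed Set]
A set \(T\subset[n]\) with \(R\le|T|\le N\) is \emph{witnessed} if there is a set \(K\subset[n]\setminus T\) such that \(K\) induces a connected subgraph of \(G\), \(|K|\le M|T|\), and every vertex of \(T\) has at least two neighbors in \(K\).
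\end{defin}

\begin{lem}\label{lem:extract}
If the growth procedure finishes, from any seed set, then a witnessed set \(T\subset S_{J+1}\) can be found in polynomial time.
\end{lem}

\begin{proof}
Consider round \(J\). For each \(v\in S_{J+1}\), choose a path through the layers from \(F_0\) to \(v\), and another from \(F_0'\) to \(v\). Together they form a path \(P_v\) with \(2h_J+3\) vertices, whose only vertex in \(S_{J+1}\) is its midpoint \(v\). View \(P_v\) as an edge between its two ends. This defines a loopless multigraph on \(S_J\) with \(R|S_J|\) edges. Some component of it has \(a\ge2\) vertices and \(b\ge Ra\) edges.

Choose a spanning tree of this component. Let \(T\) be the set of midpoints of the \(b-a+1\) edges outside the tree. Then \(R\le b/2\le|T|\le2Rk_J\le N\). Let \(K\) consist of all vertices of the \(b\) paths, except those in \(T\). The paths of the spanning tree connect the \(a\) ends inside \(K\), and every other vertex of \(K\) is joined to an end along half of a path. Thus \(K\) is connected. Each \(v\in T\) has two neighbors in \(K\), and \(|K|\le(2h_J+3)b\le M|T|\).
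\end{proof}

\begin{lem}\label{lem:witness}
There are constants \(\delta_0\in(0,1)\) and \(q_1\) such that, if \(q\ge q_1\), then with probability \(1-o(1)\) every witnessed set contains at least \(\delta_0N\) vertices of a single community.
\end{lem}

\begin{proof}
Every vertex has expected degree at most \(2d\). There are at most \(4^u\) plane trees with \(u\) vertices, and each has at most \(n(2d)^{u-1}\) embeddings in \(G\) in expectation. Hence
\begin{equation}\label{eq:connected}
\sum_{|K|=u}\Pr(K\text{ is connected})\le n(8d)^u.
\end{equation}

Let \(C_1:=2\eu dM(8d)^{2M}\), \(\theta:=1/(2\eu^2dC_1)\), and \(q_1:=M/\theta\). Fix an integer \(t\) with \(R\le t\le N\) and a set \(K\) with \(|K|\le Mt\). Call a community \(V_i\) \emph{heavy} if \(|K\cap V_i|\ge\theta N\). Call a vertex \(v\notin K\) \emph{light} if its community is not heavy.

For \(v\notin K\), let \(\gamma_v\) be the expected number of neighbors of \(v\) in \(K\). Then \(\sum_v\gamma_v\le2dMt\) and \(\gamma_v\le dMt/N\). If \(v\) is light, then also \(\gamma_v\le\mu\theta+d|K|/n\le2d\theta\). Put \(\alpha_t:=\min\{2d\theta,dMt/N\}\).

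Let \(X_K\) be the number of light vertices with at least two neighbors in \(K\). It is a sum of independent indicators, it is independent of the edges inside \(K\), and
\[\E X_K\le\frac12\sum_{v\text{ light}}\gamma_v^2\le\alpha_tdMt.\]
The Chernoff bound \(\Pr(X\ge x)\le(\eu\,\E X/x)^x\) gives \(\Pr(X_K\ge t/2)\le(2\eu dM\alpha_t)^{t/2}\). By~\eqref{eq:connected}, the probability that \(X_K\ge t/2\) for some \(t\) and some connected \(K\) with \(|K|\le Mt\) is at most
\[2n\sum_{t\ge R}(C_1\alpha_t)^{t/2}.\]
We always have \(C_1\alpha_t\le\eu^{-2}\), so the terms with \(t>\log^2n\) contribute \(o(1)\). For \(t\le\log^2n\), we have \(C_1\alpha_t\le N^{-3/4}\). Then \((C_1\alpha_t)^{t/2}\le N^{-3R/8}\le n^{-3/2}\) by the choice of \(R\), so these terms also contribute \(o(1)\).

Outside this exceptional event, let \(T\) be witnessed by \(K\), and put \(t:=|T|\). More than \(t/2\) vertices of \(T\) lie in heavy communities, and there are at most \(Mt/(\theta N)\) heavy communities. One of them therefore contains at least \(\theta N/(2M)\) vertices of \(T\). Take \(\delta_0:=\theta/(2M)\).
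\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
We may assume that \(s\ge4s_*\), since otherwise the claim is empty for \(C\ge2\). We have \(s_*/N=\max\{1/N,q^{1-p}\}\). Choose \(q_0\ge q_1\) so that \(\sqrt{s_*N}\le\delta_0N/4\) for all \(q\ge q_0\) and all large \(n\). The algorithm has three steps.
\begin{enumerate}
\item Split \([n]\) into \(\lceil n/(8qs)\rceil\) blocks of size at most \(8qs\). Run the growth procedure separately from every subset of size \(2s\) of every block. For each run that finishes, add the set from Lemma~\ref{lem:extract} to a list of candidates.
\item Start with \(W=\emptyset\), and go through the list. If a candidate \(T\) satisfies \(|T\cap W|\le\delta_0N/2\), make \(T\setminus W\) a new cluster and add it to \(W\). Stop early if there are \(q\) clusters.
\item Give the clusters distinct labels, and label all remaining vertices \(1\).
\end{enumerate}
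There are at most \(n\binom{8qs}{2s}\le n(4\eu q)^{2s}\) runs, and each takes polynomial time. This proves the bound on the running time.

Condition on a balanced \(\sigma\). Since \(8qs\le n\), there are at most \(N/(4s)\) blocks. Each community has at least \(N/2\) vertices, so it has at least \(2s\) vertices in some block. For each \(i\), fix such a seed set in \(V_i\), depending only on \(\sigma\). Call \(i\) \emph{successful} if the conclusion of Proposition~\ref{prop:growth} holds for this seed set. By Markov's inequality, at least \(q/2\) communities are successful with probability at least \(1-C\sqrt{s_*/s}\). Assume that this event and the event of Lemma~\ref{lem:witness} both hold.

We claim that there are at least \(\delta_0q/8\) clusters. This is clear if step (2) stops early, so suppose that it does not. Let \(i\) be successful, and let \(T\) be its candidate. Then \(|T|\ge\delta_0N\) by Lemma~\ref{lem:witness}, and \(|T\setminus V_i|\le\delta_0N/4\). Whether or not \(T\) yields a cluster, we have \(|T\cap W|\ge\delta_0N/2\) once it has been processed. Hence \(|W\cap V_i|\ge\delta_0N/4\). Summing over the successful \(i\) gives \(|W|\ge\delta_0qN/8\). Every cluster has at most \(N\) vertices, which proves the claim.

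By Lemma~\ref{lem:witness} and the rule in step (2), every cluster contains at least \(\delta_0N/2\) vertices of some community. The clusters are disjoint and \(|V_i|\le2N\), so one community plays this role for at most \(4/\delta_0\) clusters. We can therefore match at least \(\delta_0^2q/32\) clusters to distinct communities. This gives
\[\ov(\hat\sigma,\sigma)\ge\frac1n\cdot\frac{\delta_0^2q}{32}\cdot\frac{\delta_0N}{2}=\frac{\delta_0^3}{64}=:\delta.\]
All estimates are uniform over balanced \(\sigma\), and \(\sigma\) is balanced with probability \(1-o(1)\).
\end{proof}

\begin{rem}
The algorithm also succeeds at the task considered in Theorem~\ref{thm:lower}. Run it after a uniform permutation of the vertices, and let \(f\) be the indicator that \(1\) and \(2\) lie in the same cluster. Clusters have at most \(N\) vertices, so \(\E f=\E f^2=O(1/q)\). If the events in the proof hold with probability at least \(1/2\), then \(\Pr(f=1,\sigma_1=\sigma_2)=\Omega(1/q)\). Thus \(\E[fw_{12}]=\Omega(1)\) for large \(q\), and the normalized correlation of \(f\) with \(w_{12}\) is bounded away from zero.
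\end{rem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For part (1), take \(s:=\lceil s_*\log q\rceil\) in Theorem~\ref{thm:upper}. This is allowed for large \(n\), because \(s/N\le2\max\{1/N,q^{1-p}\}\log q\to0\). The running time is \(n^{O(1)}\exp(O(s_*\log^2q))\), and the failure probability is at most \(C/\sqrt{\log q}+o(1)\to0\).

For part (2), take \(r:=p+1/\log q\), which lies in \([1,2]\) for large \(q\), and \(\eps:=\log(1/\lambda)/(2\log q)\). Then \(q^r=\eu q^p\) and \(d\lambda^r=\eu^{-2\eps}\). Since \(\bar\pi\le dq/n\le dn^{\chi_0-1}=o(\eps)\), we have \(d\lambda^r\le\eu^{-\eps}(1-\bar\pi)\) for large \(n\). Theorem~\ref{thm:lower} now gives \(\Corr_{\le D}^2=O(q\log q/n)\) for all \(1\le D\le cn/(q^p\log^2q)\).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS18} E. Abbe and C. Sandon. Proof of the achievability conjectures for the general stochastic block model. \emph{Comm. Pure Appl. Math.} 71, 2018.

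\bibitem{BMNN16} J. Banks, C. Moore, J. Neeman, and P. Netrapalli. Information-theoretic thresholds for community detection in sparse networks. In \emph{COLT}, 2016.

\bibitem{BCCFV10} A. Bhaskara, M. Charikar, E. Chlamt\'a\v{c}, U. Feige, and A. Vijayaraghavan. Detecting high log-densities: an \(O(n^{1/4})\) approximation for densest \(k\)-subgraph. In \emph{STOC}, 2010.

\bibitem{BLM15} C. Bordenave, M. Lelarge, and L. Massouli\'e. Non-backtracking spectrum of random graphs: community detection and non-regular Ramanujan graphs. In \emph{FOCS}, 2015.

\bibitem{CGV25a} A. Carpentier, C. Giraud, and N. Verzelen. Phase transition for stochastic block model with more than \(\sqrt n\) communities. arXiv:2509.15822, 2025.

\bibitem{CGV25b} A. Carpentier, C. Giraud, and N. Verzelen. Phase transition for stochastic block model with more than \(\sqrt n\) communities (II). arXiv:2511.21526, 2025.

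\bibitem{CMSW25} B. Chin, E. Mossel, Y. Sohn, and A. S. Wein. Stochastic block models with many communities and the Kesten-Stigum bound. arXiv:2503.03047; extended abstract in \emph{COLT}, 2025.

\bibitem{DKMZ11} A. Decelle, F. Krzakala, C. Moore, and L. Zdeborov\'a. Asymptotic analysis of the stochastic block model for modular networks and its algorithmic applications. \emph{Phys. Rev. E} 84, 2011.

\bibitem{DHSS25} J. Ding, Y. Hua, L. Slot, and D. Steurer. Low degree conjecture implies sharp computational thresholds in stochastic block model. arXiv preprint, 2025.

\bibitem{DKWB24} Y. Ding, D. Kunisky, A. S. Wein, and A. S. Bandeira. Subexponential-time algorithms for sparse PCA. \emph{Found. Comput. Math.} 24, 2024.

\bibitem{FJSW26} D. Fu, C. Jones, Y. Sohn, and A. S. Wein. Degree-\(o(n)\) optimality of Approximate Message Passing. arXiv:2611.35830, 2026.

\bibitem{GK71} C. Gruber and H. Kunz. General properties of polymer systems. \emph{Comm. Math. Phys.} 22, 1971.

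\bibitem{HLL83} P. W. Holland, K. B. Laskey, and S. Leinhardt. Stochastic blockmodels: first steps. \emph{Social Networks} 5, 1983.

\bibitem{Hop18} S. B. Hopkins. \emph{Statistical Inference and the Sum of Squares Method}. PhD thesis, Cornell University, 2018.

\bibitem{HS17} S. B. Hopkins and D. Steurer. Efficient Bayesian estimation from few samples: community detection and related problems. In \emph{FOCS}, 2017.

\bibitem{KMS16} V. Kanade, E. Mossel, and T. Schramm. Global and local information in clustering labeled block models. \emph{IEEE Trans. Inform. Theory} 62, 2016.

\bibitem{Lee26} H. Lee. Robust reconstruction on trees with a growing alphabet. arXiv preprint, 2026.

\bibitem{Li26} Z. Li. Algorithmic contiguity from low-degree heuristic II: predicting detection-recovery gaps. arXiv:2604.17410, 2026.

\bibitem{Mas14} L. Massouli\'e. Community detection thresholds and the weak Ramanujan property. In \emph{STOC}, 2014.

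\bibitem{Mos01} E. Mossel. Reconstruction on trees: beating the second eigenvalue. \emph{Ann. Appl. Probab.} 11, 2001.

\bibitem{MNS18} E. Mossel, J. Neeman, and A. Sly. A proof of the block model threshold conjecture. \emph{Combinatorica} 38, 2018.

\bibitem{MS04} E. Mossel and M. Steel. A phase transition for a random cluster model on phylogenetic trees. \emph{Math. Biosci.} 187, 2004.

\bibitem{SW22} T. Schramm and A. S. Wein. Computational barriers to estimation from low-degree polynomials. \emph{Ann. Statist.} 50, 2022.

\bibitem{SW25} Y. Sohn and A. S. Wein. Sharp phase transitions in estimation with low-degree polynomials. arXiv:2502.14407, 2025.

\end{thebibliography}

\end{document}
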